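# Emptiness formation and large deviations for the Heisenberg antiferromagnet in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The probability that the ground state of the spin-½ Heisenberg antiferromagnet on $\mathbb Z^d$ displays a prescribed pattern in a region of size $R$ is shown to be $\exp(-(I+o(1))R^{d+1})$, in every dimension. The rate $I$ depends only on the coarse-grained pattern and is the common value of two convex control problems in duality. In particular, the emptiness formation probability has a sharp decay rate, which is positive and finite. The result extends to a range of XXZ models.

## Introduction

We study atypical spin patterns in the ground state of the spin-½ XXZ model
$$\sum_{x\sim y}\big(S^1_xS^1_y+S^2_xS^2_y+\Delta S^3_xS^3_y\big)\tag{0.1}$$
on a large even torus of dimension $d$. The case $\Delta=1$ is the Heisenberg antiferromagnet. Measuring $S^3$ at every site produces a random configuration, and we ask how unlikely it is to see a given pattern in a dilated region $RB$. When all spins of the pattern are parallel, this is the *emptiness formation probability*. Because magnetization is conserved, such a pattern has to be prepared during an imaginary time of order $R$. Its cost is therefore of order $R^{d+1}$.

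For the chain, the rate was predicted from integrability by Korepin, Lukyanov, Nishiyama and Shiroishi [KLNS], and obtained exactly at $\Delta=0$ and $\Delta=\frac12$ in [STN, KMST]. Abanov [Ab] proposed that it is in general the action of an optimal hydrodynamic flow in imaginary time. In arbitrary dimension, Crawford, Ng and Starr [CNS] proved upper and lower bounds of the form $\exp(-cR^{d+1})$, with different constants. To our knowledge this is the best result for $d\ge2$, where the existence of the rate was open.

We prove that the rate exists and is given by a hydrodynamic variational problem (Theorems 5.1 and 6.1). If the pattern converges weakly to a profile $u$ on $B$, its probability is $\exp(-(I_B(u)+o(1))R^{d+1})$, where
$$\tfrac12 I_B(u)=\inf\Big\{\iint L(m,j):\ \partial_tm+\operatorname{div}j=0,\ m(0)=u\text{ on }B\Big\}=\sup_\phi\Big\{\int_B\phi(0)u-\iint\Phi(\partial_t\phi,\nabla_x\phi)\Big\}.$$
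Here $\Phi$ is the free energy of the model in a magnetic field and an imaginary gauge field, and $L$ is its convex conjugate. The result is unconditional for all $\Delta>0$ if $d\le2$, and for $0<\Delta\le1$ in every dimension. Other values of $\Delta$, including $\Delta=0$, are covered only under two assumptions on the magnetization curve. We do not compute $I_B$ in closed form.

Such pairs of dual problems appear in optimal transport [BB] and in first order mean field games with local coupling [LL]. Our duality argument on bounded cylinders follows Cardaliaguet [Ca]. The supremum yields the upper bound on the probability and the infimum yields the lower bound. We must also show that no gap between them arises at infinity, although very little is known about $\Phi$ near the origin.

The main difficulty is the lower bound. States carrying a current have no known mixing property, and the conservation law prevents one from simply juxtaposing them. For dimers, this problem was solved by Cohn, Kenyon and Propp [CKP] in the plane, and by Chandgotia, Sheffield and Wolfram [CSW] in dimension three, using Hall's matching theorem. We likewise rely on the integrality of network flows. The new issue is that time is continuous, so local currents are unbounded. We fade out each world line gradually, restore conservation with a small additional current, and round the resulting fractional trajectory.

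Section 1 contains the notation and assumptions, and Section 2 constructs $\Phi$. The two variational problems are studied in Section 3, and trajectories with a prescribed macroscopic behavior are built in Section 4. Section 5 proves the main theorem, and Section 6 checks its assumptions for the antiferromagnet.

## 1. Notation and assumptions

**The model.** We write $D=d+1$ and $\nabla=(\partial_t,\nabla_x)$. The parameter $R$ is a large integer, and constants $C$ do not depend on it.

For a finite set $\Lambda$ of sites, the configurations $\sigma\in\{\pm\frac12\}^\Lambda$ form an orthonormal basis, and $M=\sum_x\sigma_x$. We multiply (0.1) by 2 and rotate one sublattice about the third axis, which does not affect the probabilities. Up to a constant, the Hamiltonian becomes
$$H_\Lambda=-\sum_{x\sim y}(S_x^+S_y^-+S_x^-S_y^+)+V_\Lambda,\qquad V_\Lambda(\sigma)=2\Delta\sum_{x\sim y}\sigma_x\sigma_y-e_0|\Lambda|,$$
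with sums over the bonds of $\Lambda$. The limit
$$\Phi_0(\lambda)=-\lim|\Lambda|^{-1}\inf\operatorname{spec}(H_\Lambda-\lambda M)$$
exists along cubes or tori, and is even and convex. We choose $e_0$ so that $\Phi_0(0)=0$.

For even $n$, let $\psi_n$ be a nonnegative normalized ground state on $(\mathbb Z/n\mathbb Z)^d$, and let $\mathbb P_n=\psi_n^2$. A configuration is identified with the measure $R^{-d}\sum_x\sigma_x\delta_{x/R}$, and $\langle g,\sigma\rangle$ is the integral of $g$ against it. The distance between two scalar or vector measures, denoted $\operatorname{dist}$, is the supremum of their difference over 1-Lipschitz test functions bounded by 1.

**Trajectories.** Let $\Omega=[0,T]\times\Omega'$ be a box, and let $\Lambda$ be the set of lattice points of $R\Omega'$, taken half-open. A *mark* is a pair formed by a time in $[0,RT]$ and a bond meeting $\Lambda$.

A *trajectory* consists of an initial configuration and a finite set $\gamma$ of marks. At a mark on an inner bond, the two spins must be opposite and are exchanged. At a mark on a bond leaving $\Lambda$, the spin in $\Lambda$ is flipped. The trajectory is *closed* if it has no marks of the second kind.

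Let $d\gamma=\sum_k\frac1{k!}\mathrm{Leb}^{\otimes k}$ be the natural measure on finite sets of marks. The weight $\mathbf W$ of a set of trajectories is the integral of $\exp(-\int V_\Lambda(\sigma_t)\,dt)\,d\gamma$, summed over initial configurations. By the Dyson expansion, $\langle\sigma,e^{-RTH_\Lambda}\sigma'\rangle$ is the weight of the closed trajectories from $\sigma$ to $\sigma'$. We use the standard identities
$$\int\sum_{\gamma'\subset\gamma}F(\gamma',\gamma\setminus\gamma')\,d\gamma=\iint F(\gamma_1,\gamma_2)\,d\gamma_1d\gamma_2,\tag{1.1}$$
$$\int e^{\theta|\gamma\cap E|}\,d\gamma=\exp\big(|E^c|+e^\theta|E|\big).\tag{1.2}$$
In particular, the trajectories with more than $AR^D$ marks have weight at most $e^{(C-A)R^D}$.

Each mark moves one unit of magnetization in a direction $e\in\{\pm e_1,\dots,\pm e_d\}$. We locate it at an end $x\in\Lambda$ of its bond. The *field* $U^R$ of a trajectory is the vector measure defined, for $F=(F_0,F')$, by
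$$R^D\langle F,U^R\rangle=\sum_x\int F_0\big(\tfrac tR,\tfrac xR\big)\sigma_t(x)\,dt+\sum_{\text{marks}}F'\big(\tfrac tR,\tfrac xR\big)\cdot e.$$
Let $\phi\in C^1$. If the trajectory is closed, or if $\phi$ vanishes near the lateral boundary, then
$$\langle\phi(T),\sigma_{RT}\rangle-\langle\phi(0),\sigma_0\rangle=\langle\nabla\phi,U^R\rangle+o(1)\,R^{-D}|\gamma|.\tag{1.3}$$

**Assumptions.** Throughout Sections 2–5 we assume:

- **(H1)** $\Phi_0(\lambda)=o(\lambda)$ as $\lambda\to0$.
- **(H2)** Either $d\le2$, or $\Phi_0(\lambda)>0$ for all $\lambda\ne0$.

Condition (H1) excludes spontaneous magnetization along the third axis. Some such condition is needed, since parallel spins cost nothing in a ferromagnet. Condition (H2) excludes a magnetization plateau when $d\ge3$. It is used only to cut off test functions at spatial infinity.

We need two classical combinatorial results.

**Lemma 1.1** ([ACG]). *Every permutation of a lattice box with sides at most $\ell$ is a product of at most $2d\ell$ permutations, each of which exchanges the ends of pairwise disjoint bonds.*

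**Lemma 1.2** (total unimodularity, [Sc]). *Every real circulation on a finite directed graph is a convex combination of integer circulations, each of which takes on every edge the floor or the ceiling of the original value.*

## 2. The free energy

### 2.1 Construction of $\Phi$

For $P=(\lambda,p)\in\mathbb R\times\mathbb R^d$, set $Z_R(P)=\int\exp(R^D\langle P,U^R\rangle)\,d\mathbf W$, with $\Omega=[0,1]^D$.

**Lemma 2.1.** *The limit $\Phi(P)=\lim R^{-D}\log Z_R(P)$ exists. For every box $\Omega$, continuous $F$ and sequence $\epsilon_R\to0$,*
$$\limsup R^{-D}\log\int\exp\big(R^D\langle F,U^R\rangle+\epsilon_R|\gamma|\big)\,d\mathbf W\le\int_\Omega\Phi(F).\tag{2.1}$$

*Proof.* Constant trajectories and (1.2) give $|\log Z_k(P)|\le Ck^D$, locally uniformly in $P$.

Fix $k$ and pack $R\Omega$ with cubes of side $k$, consecutive in time and separated in space by layers one site thick. No mark then meets two cubes. A trajectory is determined by its restrictions to the cubes, by the remaining marks, and by its initial configuration, for which there are $e^{O(R^d)}$ choices.

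The uncovered region and the bonds leaving the cubes form a fraction $O(1/k)+o(1)$ of the volume. By (1.2), the remaining marks and the remaining terms of the exponent contribute a factor at most $e^{CR^D/k}$. On each cube, $F$ differs from a constant by $o(1)$. Hence the left side of (2.1) is at most
$$\int_\Omega k^{-D}\log Z_k(F(z))\,dz+C/k.$$
For constant $F$ this proves that the limit exists. Dominated convergence then gives (2.1). ∎

**Lemma 2.2.** *The function $\Phi$ is convex, even in $\lambda$ and even in $p$. It satisfies*
$$\max\{\Phi_0(\lambda),\Phi(0,p)\}\le\Phi(\lambda,p)\le\Phi_0(\lambda)+\sum_i(\cosh p_i-1),\tag{2.2}$$
$$\tfrac12|\lambda|-C\le\Phi_0(\lambda)\le\tfrac12|\lambda|,\qquad \Phi(0,p)/|p|\to\infty\ \text{ as }|p|\to\infty.\tag{2.3}$$

*Proof.* Convexity follows from Hölder's inequality. The symmetries come from time reversal and spin flip.

We have $Z_R(P)=\langle\mathbf 1,e^{RA}\mathbf 1\rangle$. Here $A$ is $-H_\Lambda+\lambda M$ with each hopping term multiplied by $e^{p\cdot e}$, plus boundary flips of total norm $O(R^{d-1})$. For $p=0$, the matrix $A$ is symmetric and has a nonnegative top eigenvector. Since $\|\mathbf 1\|^2=2^{|\Lambda|}$, this gives $\Phi(\lambda,0)=\Phi_0(\lambda)$. The first inequality of (2.2) follows by symmetry and convexity. The second follows by bounding $\|e^{RA}\|$ through the symmetric part of $A$.

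The bounds on $\Phi_0$ follow from $|M|\le|\Lambda|/2$ and from the fully polarized states.

Finally, start from the alternating configuration. In each time window of length $1/k$, move every up spin by one step in a fixed coordinate direction, using flips at the boundary. These trajectories show that $\Phi(0,p)\ge\frac k2|p_i|-\frac k2\log k-C$ for all $k$ and $i$. ∎

Let $L(m,j)=\sup_{\lambda,p}\{\lambda m+p\cdot j-\Phi(\lambda,p)\}$. It is convex, nonnegative and superlinear. It vanishes at $0$, is finite near $0$, and is infinite for $|m|>\frac12$. Also, (H1) and (2.2) give
$$\Phi(P)=o(|P|)\quad\text{as }P\to0.\tag{2.4}$$

### 2.2 Rearranging a configuration

**Lemma 2.3.** *Let $\Lambda$ be the set of lattice points of a fixed cube dilated by $R$. Let $\sigma,\sigma'$ be configurations on $\Lambda$ with the same total magnetization.*

*(i) For each $\tau>0$, we have $\langle\sigma,e^{-\tau RH_\Lambda}\sigma'\rangle\ge e^{-C_\tau R^D}$.*

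*(ii) For each $\epsilon>0$, there are $\tau,\delta>0$ such that $\langle\sigma,e^{-\tau RH_\Lambda}\sigma'\rangle\ge e^{-\epsilon R^D}$ whenever $\operatorname{dist}(\sigma,\sigma')\le\delta$ and $R$ is large.*

*Proof.* Cut $\Lambda$ into $k^d$ almost equal boxes, ordered so that consecutive boxes are adjacent. Let $a_i,b_i$ be the numbers of up spins of $\sigma,\sigma'$ in box $i$, and set $F_i=\sum_{l\le i}(a_l-b_l)$. If $\delta$ is small in terms of $k$, every $|F_i|$ is at most half the size of the smallest box.

We transfer $F_i$ up spins from box $i$ to box $i+1$, once for each $i$. Between its two transfers, box $i$ contains $a_i+F_{i-1}$ or $a_i-F_i$ up spins, depending on their order. At least one of these numbers is feasible. Indeed, if $F_{i-1}$ and $F_i$ have opposite signs, both numbers lie between $a_i$ and $b_i$. If they have the same sign, one of the two changes moves $a_i$ in the direction in which at least half the capacity is available. These constraints concern consecutive edges of a path, so one ordering satisfies them all.

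We finish by rearranging each box. By Lemma 1.1, the whole procedure takes at most $Ck^{d-1}R$ layers and $CR^D/k$ exchanges. Giving the layers equal time windows, we obtain a weight at least
$$\exp\Big(-CR^D\big(\tau+k^{-1}\log(2+k^{d-1}/\tau)\big)\Big).$$
For (i), take $k=1$, where no transfer is needed. For (ii), take $\tau$ small and then $k$ large. ∎

## 3. Two variational problems

Fix a bounded open set $B\subset\mathbb R^d$ with $|\partial B|=0$, and a measurable $u:B\to[-\frac12,\frac12]$. Consider Lipschitz functions $\phi$ with $\phi(0,\cdot)=0$ outside $B$, and set
$$\mathcal D(\phi)=\int_B\phi(0)u-\iint\Phi(\nabla\phi),$$
where the last integral is over the domain of $\phi$. We define
$$I_B(u)=2\sup\{\mathcal D(\phi):\ \phi\text{ compactly supported in }[0,\infty)\times\mathbb R^d\}.\tag{3.1}$$
Smooth functions give the same supremum. To see this, replace $\phi$ by $\operatorname{sgn}\phi\,(|\phi|-\delta)_+$, so that $\phi(0)$ has compact support in $B$. Then extend it by $\phi(0)$ for $t<0$, delay it slightly and mollify.

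A *flow issued from $u$* is a compactly supported integrable field $U=(m,j)$ on $(0,\infty)\times\mathbb R^d$ such that
$$\iint\nabla\phi\cdot U=-\int\phi(0)\,m_0\quad\text{for all Lipschitz }\phi,\tag{3.2}$$
for some $m_0$ with $|m_0|\le\frac12$ and $m_0=u$ on $B$. Taking $\phi=1$ shows that $\int m_0=0$. By Fenchel's inequality,
$$\mathcal D(\phi)\le\iint_{\{\nabla\phi\ne0\}}L(U)\tag{3.3}$$
whenever the domain of $\phi$ contains the support of $U$.

### 3.1 Duality in a cylinder

Let $\Omega_N=[0,N]\times[-N,N]^d$. Let $\mathcal V_N$ be the supremum of $\mathcal D$ over functions defined on $\Omega_N$, with no condition on the top or lateral boundary. Fix an integer $N_0$ such that $B'=[-N_0,N_0]^d$ contains $\overline B$ and $|B'|\ge4|B|$.

**Lemma 3.1.** *For $N\ge N_0$, the value $\mathcal V_N$ is finite. It equals the minimum of $\iint L(U)$ over the flows issued from $u$ and supported in $\Omega_N$.*

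*Proof.* Take configurations on $RB'$ with $M=0$ that converge to $u$ on $B$. Join them in time $N_0R$ to the alternating configuration, which converges to $0$. By Lemma 2.3(i), these trajectories have weight at least $e^{-CR^D}$. Then (1.3) and (2.1), with $F=-\nabla\phi$, give $\mathcal D(\phi)\le C$ for all admissible $\phi\in C^1(\Omega_{N_0})$. Since $\Phi\ge0$, the same bound holds on $\Omega_N$.

As in [Ca, Lemma 2.1], we apply the Fenchel–Rockafellar theorem to the operator $\nabla:C^1\to C^0$. The functional $F\mapsto\iint\Phi(F)$ is convex and continuous on $C^0(\Omega_N;\mathbb R^D)$. Because $L$ is superlinear, its conjugate is $\iint L(U)$ on absolutely continuous measures and $+\infty$ on the others [Ro].

The supremum over $C^1$ functions therefore equals the minimum of $\iint L(U)$ under the constraint $\iint\nabla\phi\cdot U=-\int_B\phi(0)u$ for all admissible $\phi\in C^1$. Extended by zero, a minimizer is divergence free for $t>0$ and has $|m|\le\frac12$. So $m$ is weakly continuous in time and has an initial trace $m_0$, equal to $u$ on $B$. This gives (3.2) for $C^1$ functions, and for Lipschitz ones by mollification. Inequality (3.3) completes the proof. ∎

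### 3.2 Absence of a gap at infinity

**Proposition 3.2.** *We have $\lim_{N\to\infty}\mathcal V_N=\frac12I_B(u)$. Consequently*
$$I_B(u)=2\inf\Big\{\iint L(U):\ U\text{ a flow issued from }u\Big\}<\infty.$$

*Proof.* The inequality $\mathcal V_N\ge\frac12I_B(u)$ follows from Lemma 3.1 and (3.3). Fix $\epsilon>0$. Given $\phi$ on $\Omega_N$ with $\mathcal D(\phi)\ge0$, we make it compactly supported at a loss of at most $C\epsilon$. None of the parameters below depends on $\phi$ or $N$. Write $[s]_K$ for the truncation of $s$ to $[-K,K]$.

*Step 1: truncation.* Let $U^*$ be optimal in $\Omega_{N_0}$. We have $\mathcal D(\phi)=\mathcal D([\phi]_K)+\mathcal D(\phi-[\phi]_K)$, and by (3.3),
$$\mathcal D(\phi-[\phi]_K)\le\iint_{\{|\phi|>K\}}L(U^*)\le\mathcal V_{N_0}.\tag{3.4}$$
Hence $\iint\Phi(\nabla[\phi]_K)\le E:=\frac12K|B|+\mathcal V_{N_0}$. Put $f=[\phi]_K/K$. By (2.2) and (2.3), as $K\to\infty$,
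$$\iint_{\Omega_{N_0}}|\partial_tf|\le|B|+o(1),\qquad\iint_{\Omega_{N_0}}|\nabla_xf|=o(1).$$
By Poincaré's inequality, $f$ is within $o(1)$ in $L^1(\Omega_{N_0})$ of its spatial mean over $B'$. Since $f(0)=0$ outside $B$, the mean of $|f(t)|$ over $B'\setminus B$ is at most $\frac13+o(1)$ for each $t\le N_0$. It follows that $\{|f|=1\}\cap\Omega_{N_0}$ has measure $o(1)$.

We can thus fix $K$ so that the middle term of (3.4) is at most $\epsilon$. From now on $|\phi|\le K$ and $\iint\Phi(\nabla\phi)\le E$.

*Step 2: cutoff in time.* Choose $\delta>0$ with $\delta|B|\le\epsilon$, and set $\omega(T)=T\Phi_0(\delta/T)$. This function is nonincreasing and tends to $0$ by (H1). If $\phi(\cdot,x)$ changes by $\delta$ over a time interval of length at most $T$, Jensen's inequality shows that the integral of $\Phi(\nabla\phi(\cdot,x))$ over this interval is at least $\omega(T)$.

Let $\epsilon_1=\epsilon\delta/K$ and let $q\ge E/\epsilon_1$ be an integer. Choose times $T_0<\dots<T_q$ with $T_{i+1}\ge2T_i$ and
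$$\omega(T_{i+1})\big(|B|+E/\omega(T_i)\big)\le\epsilon_1.$$
If $\Phi_0$ vanishes near $0$, we require $\omega(T_0)=0$ instead of this inequality.

For $N\ge T_q$, the integral of $\Phi(\nabla\phi)$ over some slab $T_i<t<T_{i+1}$ is at most $\epsilon_1$. Set $T=T_{i+1}$ and pick $\tau\in[T/2,T]$ such that $\int\Phi(0,\nabla_x\phi(\tau))\,dx\le2\epsilon_1/T$. At each point of $X=\{|\phi(\tau)|>2\delta\}$, either $|\phi(T_i)|>\delta$ or $|\phi(\tau)-\phi(T_i)|>\delta$. Hence $\omega(T)|X|\le2\epsilon_1$.

Define
$$\zeta=\operatorname{sgn}\phi\,(|\phi|-2\delta)_+\quad(t\le\tau),\qquad \zeta(t)=[\zeta(\tau)]_{(K-\delta(t-\tau)/T)_+}\quad(t\ge\tau).$$
After time $\tau$, the gradient of $\zeta$ is either $(0,\nabla_x\zeta(\tau))$ or $(\pm\delta/T,0)$, and the second case occurs only over $X$. This phase lasts $KT/\delta$ and costs at most $(K/\delta)(2\epsilon_1+\omega(T)|X|)\le4\epsilon$. Therefore $\mathcal D(\zeta)\ge\mathcal D(\phi)-5\epsilon$, and $\zeta=0$ after time $T^*=T_q(1+K/\delta)$.

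*Step 3: cutoff in space.* Let $b\ge0$ be compactly supported and 1-Lipschitz, with $b\ge K$ on $B$. For $N$ large, $[\zeta]_{b(x)}$ is admissible in (3.1). By (2.2), the additional cost is at most $C\iint_{\{\zeta\ne0\}}|\nabla b|^2$.

If $d\le2$, we can make $\int|\nabla b|^2$ arbitrarily small. If $d\ge3$, then $\omega>0$ by (H2), so $\{\zeta\neq0\}$ has measure at most $T^*(|B|+E/\omega(T_q))$. It then suffices to take $\sup|\nabla b|$ small. In both cases the loss is at most $\epsilon$. ∎

## 4. Trajectories with a prescribed field

For a constant vector $U$, define, with $\Omega=[0,1]^D$,
$$\widehat L(U)=-\lim_{r\to0}\liminf_{R\to\infty}R^{-D}\log\mathbf W\big(\operatorname{dist}(U^R,U)\le r\big).$$
This function is lower semicontinuous, nonnegative because $\Phi(0)=0$, and infinite for $|m|>\frac12$. The key point is that pieces realizing these local costs can be glued together.

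**Lemma 4.1.** *Given a box $\Omega$ and $A,\epsilon>0$, there is $\delta>0$ with the following property. Suppose that:*

- *$\bar U=(\bar m,\bar\jmath)$ is smooth and divergence free on $[0,\infty)\times\mathbb R^d$, with $|\bar m|\le\frac12$ and $|\bar U|\le A$;*
- *$Q_1,\dots,Q_q$ are disjoint closed cubes in the interior of $\Omega$, and $|\Omega\setminus\bigcup Q_i|\le\delta$;*
- *$U_i$ are vectors with $\widehat L(U_i)\le A$ and $|\bar U-U_i|\le\delta$ on $Q_i$.*

*Then*
$$\liminf R^{-D}\log\mathbf W\big(\operatorname{dist}(U^R,\bar U)\le\epsilon\big)\ge-\sum_i|Q_i|\widehat L(U_i)-\epsilon.\tag{4.1}$$
*If $\bar U$ vanishes near the lateral boundary and $\int_{\Omega'}\bar m(0)=0$, then (4.1) also holds for closed trajectories with any prescribed attainable total magnetization $M_R=o(R^d)$.*

We postpone the proof and first identify the local cost.

### 4.1 The local cost

**Proposition 4.2.** *We have $\widehat L\le L$.*

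*Proof.* We first show that $\widehat L$ is convex. Let $\widehat L(U_1)$ and $\widehat L(U_2)$ be finite, and choose a unit vector $\nu\perp U_1-U_2$. Let $f:\mathbb R\to[0,1]$ be smooth and periodic, equal to $0$ and to $1$ on almost half a period each. The field
$$\bar U(z)=U_2+f(k\,\nu\cdot z)(U_1-U_2)$$
is divergence free, and it is weakly close to $\frac12(U_1+U_2)$ for large $k$. Apply Lemma 4.1 with cubes on which $\bar U$ equals $U_1$ or $U_2$. This gives midpoint convexity, and lower semicontinuity then gives convexity.

Let $\Phi$ be differentiable at $P$, and set $U=\nabla\Phi(P)$. Consider the probability measure $Z_R(P)^{-1}\exp(R^D\langle P,U^R\rangle)\,d\mathbf W$. For continuous $F$,
$$\int\Phi(P+sF)-\Phi(P)=s\int F\cdot U+o(s).$$
By (2.1) and Chebyshev's inequality, $\langle F,U^R\rangle\to\int F\cdot U$ in probability. By (1.2), the mass of $U^R$ is bounded with probability tending to one. So $\operatorname{dist}(U^R,U)\to0$ in probability, which yields $\widehat L(U)\le P\cdot U-\Phi(P)$.

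Thus the conjugate $\widehat L^*$ lies above the tangent plane of $\Phi$ at every point of differentiability. These points are dense, so $\widehat L^*\ge\Phi$. Hence $\widehat L=\widehat L^{**}\le L$. ∎

### 4.2 Proof of Lemma 4.1

We choose small parameters in the order $\kappa,\ a\le\kappa,\ \delta,\ \theta,\ \theta'$, and then let $R\to\infty$. Constants $C$ depend only on the model, $\Omega$ and $A$. Constants $C'$ may also depend on the cutoff $\chi$ introduced below. Let $\Psi(s)=s\log(e+s)$. This function is convex and satisfies $\Psi(2s)\le4\Psi(s)$.

*Step 1: the pieces.* Choose cubes $Q_i'\subset\operatorname{int}Q_i$ so that the *shell* $\Omega\setminus\bigcup Q_i'$ has volume at most $2\delta$. Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ near $\bigcup Q_i'$ and compactly supported in $\bigcup\operatorname{int}Q_i$.

Place in each $RQ_i$ a largest lattice cube with integer times. An *input* is a family of trajectories, one in each of these cubes, and $\gamma$ denotes the set of all its marks. By a diagonal argument, there is a set $\mathcal E$ of inputs whose fields converge uniformly to the $U_i$, with product weight
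$$\mathbf W(\mathcal E)\ge\exp\Big(-R^D\Big(\sum_i|Q_i|\widehat L(U_i)+o(1)\Big)\Big).$$

Give each site of each cube a label, and exchange the labels at inner marks. A label $\alpha$ has a position $X_\alpha(t)$ and a spin $\sigma_\alpha(t)$, and its spin changes only at boundary flips. Let $\nu_{\alpha,k}$ be its number of moves during $[k,k+1]$.

After discarding at most half the weight of $\mathcal E$, we may assume that
$$|\gamma|\le CR^D,\qquad\#\{\text{marks in the shell}\}\le\kappa R^D,\qquad\sum_{\alpha,k}\Psi(\nu_{\alpha,k})\le CR^D.\tag{4.2}$$
The first two bounds follow from (1.2) when $\delta$ is small.

For the third, note that $\mathbf W$ is at most $e^{CR^D}$ times the law of a rate-one Poisson process of marks. Under this law, for a fixed $k$ and numbers $\beta_\alpha\ge0$, the exponential martingale gives
$$\mathbb E\exp\sum_\alpha\beta_\alpha\nu_{\alpha,k}\le\exp\Big(d\sum_\alpha(e^{2\beta_\alpha}-1)\Big).$$
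Taking $e^{2\beta_\alpha}=1+l_\alpha$ bounds the probability that $\nu_{\alpha,k}=l_\alpha$ for all $\alpha$ by $\prod_\alpha e^{dl_\alpha}(1+l_\alpha)^{-l_\alpha/2}$. Summing over the $l_\alpha$ and using the independence of different time intervals, we get $\mathbb E\exp(\frac14\sum\Psi(\nu_{\alpha,k}))\le e^{CR^D}$. This proves the third bound.

*Step 2: fading the world lines.* Let $w_\alpha(k)$ be the minimum of $\chi(t/R,X_\alpha(t)/R)$ over $|t-k|\le1$, and interpolate linearly between integer times. For $t\in[k,k+1]$, let $\alpha$ be the label at $x$, and put
$$\mathsf n(t,x)=1+\nu_{\alpha,k-1}+\nu_{\alpha,k}+\nu_{\alpha,k+1}.$$
Outside the cubes put $\mathsf n=1$ and $w_\alpha=0$. Evaluating $\chi$ at $(t,x)/R$, we have
$$0\le\chi-w_\alpha\le\min(1,C'\mathsf n/R),\qquad|\dot w_\alpha|\le C'\mathsf n/R,\qquad\sum_x\int\Psi(\mathsf n)\,dt\le CR^D.\tag{4.3}$$
In particular, $w_\alpha=0$ whenever $\sigma_\alpha$ flips. Separating $\mathsf n\le\sqrt R$ from $\mathsf n>\sqrt R$ gives
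$$\sum_x\int\mathsf n\min(1,C'\mathsf n/R)\,dt=o(R^D).\tag{4.4}$$

A *lattice field* is a pair $(v,J)$, where $v(t,x)$ is a function and $J$ assigns to each positively oriented bond a signed measure in time. Its divergence is $\partial_tv+\operatorname{div}J$. Let $\bar U_R=(\bar m_R,\bar\jmath_R)$ be obtained by averaging $\bar m$ over lattice cells and the normal component of $\bar\jmath$ over their faces. Its divergence is exactly zero.

Define
$$v^0=w_\alpha\sigma_\alpha+(1-\chi)\bar m_R.$$
Let $J^0$ be $(1-\chi)\bar\jmath_R\,dt$ plus, at each inner mark of the input, the transfer that exchanges the two values $w_\alpha\sigma_\alpha$. Since $w_\alpha\le\chi$, we have $|v^0|\le\frac12$.

The field $Y=(v^0,J^0)-\bar U_R$ is supported near $R\operatorname{supp}\chi$. Its divergence is a function $s$ with $|s|\le C'\mathsf n/R$. By (4.3) and (4.4), the rescaled field $Y$ converges in $\operatorname{dist}$ to $\sum_i\mathbf 1_{Q_i}\chi\,(U_i-\bar U)$, uniformly on $\mathcal E$. This limit is bounded by $\delta$.

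*Step 3: restoring conservation.* Let $\xi_1$ be a smooth probability kernel on $\mathbb Z^d$ at scale $\theta R$, and $\xi_0$ one in time at scale $\theta'R$. Set $\xi=\xi_0\otimes\xi_1$.

Sending the mass $\xi_1(y)$ from $0$ to $y$ along a shortest path defines a kernel $K_1$ with $\operatorname{div}K_1=\delta_0-\xi_1$ and $\|K_1\|_1\le C\theta R$. Let $K_0$ be the compactly supported primitive of $\delta_0-\xi_0$, so that $|K_0|\le1$. The field
$$(v^1,J^1)=(1-a)\Big[(v^0,J^0)-\xi*Y-\big(K_0*\xi_1*s,\ K_1*s\big)\Big]$$
has zero divergence. For small $\theta,\theta'$, the corrections vanish near $\partial(R\Omega)$.

By the convergence of $Y$, we have $|\xi*Y|\le2\delta$ for large $R$. Moreover, $|K_0*\xi_1*s|$ is at most $C'\theta^{-d}R^{-D}$ times the integral of $\mathsf n$ over a set of volume $C\theta'R^D$. By (4.3), $\mathsf n$ is uniformly integrable, so this is at most $\delta$ for small $\theta'$. Taking $3\delta\le a/8$, we obtain
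$$|v^1-(1-a)v^0|\le a/8.$$

The current $J^1$ consists of atoms at the inner marks of the input and of a density $h$. Put $b=a/(16d)$. We claim that
$$\sum_{\text{bonds}}\int\Psi(|h|/b)\,dt\le\kappa R^D.\tag{4.5}$$
The terms $(1-\chi)\bar\jmath_R$ and $\xi*Y$ contribute at most $C\big(\delta\Psi(A/b)+\Psi(2\delta/b)\big)R^D$, which is small with $\delta$. By Jensen's inequality, $K_1*s$ contributes at most
$$C\sum_x\int\Psi(C'\theta\mathsf n/b)\,dt\le C\,(C'\theta/b)\,R^D$$
once $C'\theta\le b$. This is small with $\theta$, which proves (4.5).

*Step 4: adding marks.* Cut the time axis of each bond into consecutive windows $I$ with $\int_I|h|=b$, leaving aside a last incomplete window. By Jensen's inequality,
$$\log(e+1/|I|)=|I|\,\Psi(1/|I|)\le\int_I\Psi(|h|/b).$$
By (4.5), there are at most $\kappa R^D$ windows, and $\prod|I|\ge e^{-\kappa R^D}$.

Let $\gamma_+$ be any set consisting of one mark in each window. Replace $h$ by the transfers $\int_Ih$ at these marks. Each cumulative current changes by at most $b$, so $v^1$ changes by at most $2db=a/8$. In the closed case, $h$ vanishes on the bonds leaving $\Lambda$ and the total magnetization is zero. We then add the constant $M_R/|\Lambda|=o(1)$.

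The resulting function $v$ changes only by transfers at marks of $\gamma\cup\gamma_+$, and it satisfies
$$|v|\le\tfrac12,\qquad|v-v^0|\le a.$$

*Step 5: rounding.* Form a directed graph whose vertices are the inner marks of the input and the marks of $\gamma_+$. Its edges are the time segments between successive such marks at each site, and they carry $v+\frac12\in[0,1]$. Attach the initial segments, the final segments and the marks on bonds leaving $\Lambda$ to one exterior vertex. In the closed case, use instead a source and a sink, joined by an edge carrying the prescribed integer number of up spins.

This is a circulation. By Lemma 1.2, $v$ is the mean of a random trajectory $\sigma'$ in $R\Omega$ whose marks lie in $\gamma\cup\gamma_+$. In the closed case, $\sigma'$ is closed and has magnetization $M_R$.

Outside the shell, the probability that $\sigma'$ differs from the input at $(t,x)$ is at most $a+(\chi-w_\alpha)$. We sum this bound over space and time, and also over the four segments adjacent to each mark of $\gamma$ outside the shell. By (4.2) and (4.4), some realization $\sigma'$, which we call an *output*, has the following two properties:

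- it differs from the input on a space-time volume at most $C\kappa R^D$, counting the shell;
- all but $C\kappa R^D$ marks of $\gamma$ are kept, with the same direction.

The field of an output is thus within $C\kappa$ of $\bar U$. Its potential energy differs from that of the input by at most $C\kappa R^D$. Its set of marks is $(\gamma\cup\gamma_+)\setminus\gamma_-$, with $|\gamma_-|\le C\kappa R^D$.

*Step 6: comparison of weights.* Let $\mathcal G$ be the set of outputs. Integrating over inputs and over $\gamma_+$ gives a total weight at least $e^{-\kappa R^D}\mathbf W(\mathcal E)$.

We bound the same integral from above. Apply (1.1) to pass to the variable $\gamma\cup\gamma_+$, which has at most $CR^D$ elements. Given this set, the input is determined by $\gamma_+$ and by $e^{O(R^d)}$ choices of initial spins. Then apply (1.1) again to split off $\gamma_-$. We find
$$e^{-\kappa R^D}\mathbf W(\mathcal E)\le e^{C\kappa R^D+O(R^d)}\Big(\sum_{l\le\kappa R^D}\binom{\lceil CR^D\rceil}{l}\Big)\Big(\sum_{l\le C\kappa R^D}\frac{(CR^D)^l}{l!}\Big)\mathbf W(\mathcal G).$$
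The factor in front of $\mathbf W(\mathcal G)$ is at most $\exp(C\kappa\log(1/\kappa)R^D)$. Taking $\kappa$ small proves (4.1). ∎

## 5. The probability of a pattern

**Theorem 5.1.** *Assume (H1) and (H2). Let $B\subset\mathbb R^d$ be bounded and open, with $|\partial B|=0$. Let $s^R$ be configurations on $\mathbb Z^d\cap RB$ that converge weakly to a profile $u$. Let $n=n(R)$ be even, with $n/R\to\infty$. Then*
$$\lim_{R\to\infty}R^{-(d+1)}\log\mathbb P_n\big(\sigma=s^R\text{ on }RB\big)=-I_B(u).$$
*The rate is finite, and it is positive unless $u=0$ almost everywhere.*

Since $n(R)$ may grow arbitrarily fast, the theorem also holds for every infinite-volume limit point of $(\mathbb P_n)$.

*Proof.* Finiteness is part of Proposition 3.2. For positivity, choose $\phi$ with $\int_B\phi(0)u>0$. By (2.4), $\mathcal D(r\phi)>0$ for small $r>0$.

Write $\psi=\psi_n$, and let $H$ be the torus Hamiltonian, with ground state energy $E$. If $\Lambda$ is a fixed cube dilated by $R$, then
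$$H=H_\Lambda+H_{\rm out}+H_\partial,\qquad\|H_\partial\|\le CR^{d-1}.$$
Let $E_\Lambda$ and $E_{\rm out}$ be the ground state energies of the first two terms. We have
$$|E-E_\Lambda-E_{\rm out}|\le CR^{d-1},\qquad E_\Lambda=o(R^d).\tag{5.1}$$

*Upper bound.* Let $\phi$ be smooth and compactly supported. Choose $\Omega=[0,T]\times\Omega'$ so that $\phi$ vanishes near its top and lateral boundary, and set $G=R^D\langle\phi(0),\sigma\rangle$. We write $e^G\psi=e^{RTE}e^Ge^{-RTH}\psi$ and expand in trajectories on the torus.

Fix the restriction of the trajectory to $\Lambda$, including the marks that cross its boundary. Integrating over the other marks gives a nonnegative matrix acting on the exterior spins. It is dominated entrywise by $e^{CR^d}$ times a product of operators $e^{-tH_{\rm out}}$ and $S^\pm_y$. Its norm is therefore at most $e^{CR^d-RTE_{\rm out}}$.

By (1.3), $G=-R^D\langle\nabla\phi,U^R\rangle+o(1)|\gamma|$. So (2.1) and (5.1) yield
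$$\limsup R^{-D}\log\|e^G\psi\|\le\iint\Phi(\nabla\phi).\tag{5.2}$$
If $\phi(0)$ vanishes outside $B$, the probability of the pattern is at most $\exp(-2R^D\langle\phi(0),s^R\rangle)\,\|e^G\psi\|^2$. Optimizing over $\phi$ gives the upper bound.

Applying (5.2) to $\pm r\phi$ and using (2.4), we also see that $\sigma$ converges weakly to $0$ in $\mathbb P_n$-probability on every fixed cube.

*Reduction of the lower bound to a box.* Decompose $\psi=\sum_\eta\eta\otimes\psi_\eta$, where $\eta$ runs over the configurations on $\Lambda$. By (5.1),
$$\langle\psi,(H_{\rm out}-E_{\rm out})\psi\rangle\le CR^{d-1}.$$
By Markov's inequality and the convergence just proved, we can choose $\eta=\eta^R$ so that
$$\operatorname{dist}(\eta,0)\to0,\qquad\|\psi_\eta\|^2\ge2^{-|\Lambda|-2},\qquad\langle\psi_\eta,(H_{\rm out}-E_{\rm out})\psi_\eta\rangle\le CR^{d-1}\|\psi_\eta\|^2.$$

Discard the trajectories with marks crossing the boundary of $\Lambda$. Since $\psi\ge0$, for every configuration $\sigma$ on $\Lambda$ and every fixed $T$,
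$$\|\psi_\sigma\|\ge e^{RTE-CR^d}\,\langle\sigma,e^{-RTH_\Lambda}\eta\rangle\,\|e^{-RTH_{\rm out}}\psi_\eta\|.$$
Jensen's inequality for the last factor, together with (5.1), gives
$$\|\psi_\sigma\|\ge e^{-o(R^D)}\langle\sigma,e^{-RTH_\Lambda}\eta\rangle.\tag{5.3}$$

*Construction of the trajectories.* Fix $\epsilon>0$. By Proposition 3.2, there is a flow $U$ issued from $u$ and supported in some $\Omega_N$, with $\iint L(U)\le\frac12I_B(u)+\epsilon$. Let $m_0$ be its initial trace. We work in $\Omega=\Omega_{N+1}$, and let $\tau,\delta_1$ be the parameters given by Lemma 2.3(ii) for its base and for $\epsilon$.

Let $\rho_r$ be a smooth probability density supported in $\{0<t<r,\ |x|<r\}$, and set
$$\bar U(z)=(1-r)\int U(z+z')\rho_r(z')\,dz'.$$
This field is smooth and divergence free. For small $r$, it vanishes near the top and lateral boundary of $\Omega$, and $\operatorname{dist}(\bar m(0),m_0)\le\delta_1/4$. Moreover, $\int\bar m(0)=0$ and $\iint L(\bar U)\le\iint L(U)$.

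Since $L$ is finite near $0$, the range of $\bar U$ is a compact subset of the interior of $\{L<\infty\}$, where $L$ is continuous. We can therefore apply Lemma 4.1 and Proposition 4.2 with small cubes $Q_i$, taking for $U_i$ the values of $\bar U$ at their centers. We obtain closed trajectories with the same total magnetization as $\eta$, with fields as close as we wish to $\bar U$, and with weight at least
$$\exp\big(-R^D(\tfrac12I_B(u)+3\epsilon)\big).$$
By (1.2), we may assume that they have $O(R^D)$ marks. By (1.3), we may then assume that their initial and final configurations are within $\delta_1/4$ of $\bar m(0)$ and $0$. There are only $e^{O(R^d)}$ pairs of endpoints. Hence some such pair $\sigma',\eta'$ satisfies
$$\langle\sigma',e^{-(N+1)RH_\Lambda}\eta'\rangle\ge\exp\big(-R^D(\tfrac12I_B(u)+4\epsilon)\big).$$

Extend $s^R$ to a configuration $\sigma$ on $\Lambda$ that converges to $m_0$ and has the same total magnetization as $\eta$. This is possible because $\int m_0=0$, and because $m_0=0$ near the boundary of the cube, where $o(R^d)$ spins can be adjusted. Lemma 2.3(ii) joins $\sigma$ to $\sigma'$ and $\eta'$ to $\eta$. With $T=N+1+2\tau$, inequality (5.3) now gives
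$$\mathbb P_n(\text{pattern})\ge\|\psi_\sigma\|^2\ge\exp\big(-R^D(I_B(u)+12\epsilon+o(1))\big).$$
Since $\epsilon$ is arbitrary, the proof is complete. ∎

**Corollary 5.2.** *Under the same assumptions, the magnetization profile in $RB$ satisfies a large deviation principle for the weak topology, with speed $R^{d+1}$. The rate function is $I_B$ on profiles bounded by $\frac12$, and $+\infty$ elsewhere.*

*Proof.* There are only $e^{O(R^d)}$ patterns. Every profile bounded by $\frac12$ is a limit of patterns, and every sequence of patterns has a subsequence converging to such a profile. Theorem 5.1 applies along subsequences, and both large deviation bounds follow. ∎

## 6. Application to the antiferromagnet

**Theorem 6.1.** *Assume either that $d\le2$ and $\Delta>0$, or that $d\ge3$ and $0<\Delta\le1$. Then (H1) and (H2) hold. In particular, for every nonempty bounded open $B$ with $|\partial B|=0$, and $n/R\to\infty$,*
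$$\lim_{R\to\infty}R^{-(d+1)}\log\mathbb P_n\big(\text{all spins in }RB\text{ are up}\big)=-I_B(\tfrac12)\in(-\infty,0).$$

We use two published consequences of reflection positivity, on even tori with $v=n^d$ sites.

(a) *Gaussian domination* [DLS, KLS, KK]. Let $\Delta\ge0$. Up to a constant, the interaction on a bond is $\Delta(\sigma_x+\sigma_y)^2$. Replacing it on all bonds by $\Delta(\sigma_x+\sigma_y-c)^2$, with $c\in\mathbb R$, does not lower the ground state energy.

(b) *Long-range order* [KLS, KK]; see also [BU]. Let $d\ge3$ and $0\le\Delta\le1$, and set $M_i=\sum_xS^i_x$ in the frame of Section 1. Then $\langle\psi_n,M_1^2\psi_n\rangle\ge c_0v^2$ for some $c_0>0$ and all large $n$.

*Proof.* Take $\lambda=4d\Delta c$ in (a). This gives
$$\inf\operatorname{spec}(H-\lambda M)\ge E-\frac{\lambda^2v}{16d\Delta}.$$
Hence $\Phi_0(\lambda)\le\lambda^2/(16d\Delta)$, which proves (H1). Letting $\lambda\to0$ at fixed $n$ also shows that $M\psi_n=0$.

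For (H2) in dimension $d\ge3$, we rotate the ground state, as in [ALSSY]. Let $\psi^\theta=e^{i\theta M_2}\psi_n$, for a small fixed $\theta>0$. Its energy is at most $E+C\theta^2v$. Indeed, the first derivative in $\theta$ vanishes at $0$, and the second is a double commutator of norm at most $Cv$.

The rotation takes $M$ to $M\cos\theta\pm M_1\sin\theta$. Using $M\psi_n=0$ and (b), we get
$$\|M\psi^\theta\|^2\ge c_0v^2\sin^2\theta,\qquad\|M^2\psi^\theta\|\le\theta^2v^2+\theta v.$$
By Hölder's inequality, $\langle\psi^\theta,|M|\psi^\theta\rangle\ge c_1\theta v$ for large $n$, with $c_1>0$ independent of $\theta$.

Since $M$ commutes with $H$, spin-flip symmetry gives $H-\lambda|M|\ge\inf\operatorname{spec}(H-\lambda M)$ for $\lambda>0$. Testing on $\psi^\theta$ and letting $n\to\infty$, we obtain
$$\Phi_0(\lambda)\ge c_1\lambda\theta-C\theta^2.$$
This is positive for small $\theta$, which proves (H2). The last statement is Theorem 5.1 with $u=\frac12$. ∎

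## References

[Ab] A. G. Abanov, Hydrodynamics of correlated systems: emptiness formation probability and random matrices, in *Applications of Random Matrices in Physics*, Springer, 2006.

[ACG] N. Alon, F. R. K. Chung, R. L. Graham, Routing permutations on graphs via matchings, *SIAM J. Discrete Math.* 7 (1994).

[ALSSY] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, Bose–Einstein quantum phase transition in an optical lattice model, *Phys. Rev. A* 70 (2004).

[BB] J.-D. Benamou, Y. Brenier, A computational fluid mechanics solution to the Monge–Kantorovich mass transfer problem, *Numer. Math.* 84 (2000).

[BU] J. E. Björnberg, D. Ueltschi, Reflection positivity and infrared bounds for quantum spin systems, in *The Physics and Mathematics of Elliott Lieb*, EMS Press, 2022.

[Ca] P. Cardaliaguet, Weak solutions for first order mean field games with local coupling, in *Analysis and Geometry in Control Theory and its Applications*, Springer, 2015.

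[CKP] H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, *J. Amer. Math. Soc.* 14 (2001).

[CNS] N. Crawford, S. Ng, S. Starr, Emptiness formation probability, *Comm. Math. Phys.* 345 (2016).

[CSW] N. Chandgotia, S. Sheffield, C. Wolfram, Large deviations for the 3D dimer model, arXiv:2304.08468.

[DLS] F. J. Dyson, E. H. Lieb, B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, *J. Stat. Phys.* 18 (1978).

[KK] K. Kubo, T. Kishi, Existence of long-range order in the XXZ model, *Phys. Rev. Lett.* 61 (1988).

[KLNS] V. E. Korepin, S. Lukyanov, Y. Nishiyama, M. Shiroishi, Asymptotic behavior of the emptiness formation probability in the critical phase of XXZ spin chain, *Phys. Lett. A* 312 (2003).

[KLS] T. Kennedy, E. H. Lieb, B. S. Shastry, Existence of Néel order in some spin-½ Heisenberg antiferromagnets, *J. Stat. Phys.* 53 (1988).

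[KMST] N. Kitanine, J. M. Maillet, N. A. Slavnov, V. Terras, Emptiness formation probability of the XXZ spin-½ Heisenberg chain at Δ = ½, *J. Phys. A* 35 (2002).

[LL] J.-M. Lasry, P.-L. Lions, Mean field games, *Jpn. J. Math.* 2 (2007).

[Ro] R. T. Rockafellar, Integrals which are convex functionals, II, *Pacific J. Math.* 39 (1971).

[Sc] A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.

[STN] M. Shiroishi, M. Takahashi, Y. Nishiyama, Emptiness formation probability for the one-dimensional isotropic XY model, *J. Phys. Soc. Japan* 70 (2001).
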